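\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ups}{\upsilon}
\newcommand{\tO}{\widetilde O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Homoclinic snaking in the Swift--Hohenberg equation via unfolded Borel--Laplace transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Localized patterns born at a subcritical Turing instability are observed to lie on curves that fold infinitely often inside a narrow parameter interval. Near onset this interval is exponentially small, and its description has rested on formal asymptotics with a numerically evaluated constant. We prove this description for the cubic--quintic Swift--Hohenberg equation. For every small positive cubic coefficient we construct the pinned fronts, the snaking branches of even and odd localized solutions, and the ladder of asymmetric solutions joining them, and we find the exact asymptotics of the width of the snakes. The leading constant is expressed through a convolution equation in the Borel plane and is shown to be positive. No computer assistance is used.
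\end{abstract}

\section{Introduction}

An interface between two homogeneous states of a gradient system can be at rest only at the Maxwell point, where the two states have equal energy. Pomeau \cite{P} argued that if one of the states is periodic, then the interface locks to the pattern and stays at rest on a whole interval of parameters. Two such interfaces bound a localized patch of pattern. As the patch grows, the parameter oscillates across the interval, which is known as \emph{homoclinic snaking} \cite{WC}; see \cite{BHL} for a survey. For patterns of small amplitude the locking is invisible at every order of the amplitude expansion.

We study this phenomenon for stationary solutions of the cubic--quintic Swift--Hohenberg equation
\begin{equation}\label{eq:SH}
(1+\partial_x^2)^2u+\mu u-su^3+u^5=0,\qquad x\in\R,
\end{equation}
with $s>0$ small. Burke and Knobloch \cite{BK} found numerically that the localized solutions of this equation form intertwined ``snakes'' of even and odd solutions, joined by a ``ladder'' of asymmetric ones.

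Beck, Knobloch, Lloyd, Sandstede and Wagenknecht \cite{BKLSW} derived this structure from the hypothesis that a suitable loop of fronts exists. Van den Berg, Duchesne and Lessard \cite{BDL} constructed such loops with computer assistance, and so proved snaking in Swift--Hohenberg and Gray--Scott equations at fixed values of the coefficients. Computations of this kind do not reach the onset, where the effect is exponentially small. There the snaking was obtained by formal exponential asymptotics: by Kozyreff and Chapman \cite{KC}, \cite{CK} for the quadratic--cubic equation, by Dean, Matthews, Cox and King \cite{DMCK} for \eqref{eq:SH}, and by Villar-Sep\'ulveda \cite{V} for systems. A variational approximation was given in \cite{SM}. To our knowledge, it has remained open both to justify the asymptotic formula for the width and to prove that its leading constant is not zero.

We solve both problems for \eqref{eq:SH}. The starting point is the idea of Klime\v s \cite{K}, who, following Sternin and Shatalov \cite{SS}, unfolded the Borel transformation to a two-sided transformation on a strip in the complex time of a vector field with two merging zeros. The envelope of a front of \eqref{eq:SH} is governed by exactly this vector field. In contrast with \cite{K}, we must work in a singular direction of the Borel plane. The proof has three steps:
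\begin{itemize}
\item[i)] We modify the two-scale form of the equation near the resonances, the first of which lie at $\xi=\pm2$ in the Borel plane, and solve it on the whole strip, uniformly in $s$.
\item[ii)] We pass to the confluent limit. It is a convolution equation with positive coefficients.
\item[iii)] We correct the modified solutions to exact ones. By the variational structure, the correction enters the balance of forces only quadratically, and is negligible.
\end{itemize}

Several ingredients have precedents. Convolution systems for the harmonics of a wave packet appear in the formal work of Yang and Akylas \cite{YA}. Positivity in the Borel plane was used by Gelfreich and Sauzin \cite{GS} for the splitting constant of the H\'enon map. Complex two-scale parametrizations were applied to the Swift--Hohenberg equation, in the regime of single pulses, by Gaiv\~ao and Gelfreich \cite{GG}. Our treatment of the wave number at infinity is a far-field/core decomposition, as in \cite{LS}.

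\section{Statement of results}

Notation: We put $D=-i\frac{d}{dt}$, $P(\xi)=(1-\xi^2)^2$ and
\[
\kappa=\sqrt{3/10},\qquad \eps=\frac{9s}{40\kappa},\qquad\text{so that}\quad \eps^2=\frac{27}{160}s^2 .
\]
The letter $C$ denotes positive constants independent of $\eps$. The symbols $O$ and $o$ refer to $\eps\to0$ and are uniform in all other variables, unless stated otherwise.

\subsection{The envelope and the unfolded Borel transformation}

For $\mu=\eps^2$, the ansatz $u\approx2A(x)\cos x$ leads to the following amplitude equation and its front:
\begin{equation}\label{eq:A}
4A''=\eps^2A-3sA^3+10A^5,\qquad A(t)=\Big(\frac{\kappa\eps}{1+e^{-\eps t}}\Big)^{1/2}.
\end{equation}
The function $X=A^2/\kappa-\eps/2$ satisfies $X'=-(X^2-\eps^2/4)$, which is the vector field of \cite{K}. The front $A$ is analytic in the strip between the singularities $t=\pm i\pi/\eps$. After a rotation of the Borel plane, the \emph{unfolded Borel and Laplace transformations} attached to this strip read
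\begin{equation}\label{eq:BL}
\Cal B[f](\xi)=\frac1{2\pi}\int_\R f(t)\,e^{i\xi z}\,dt,\qquad
f(t)=\int_\R\Cal B[f](\xi)\,e^{-i\xi z}\,d\xi,\qquad z=t-\frac{i\pi}{\eps}.
\end{equation}
When $\eps\to0$ with $z$ fixed, the strip becomes a half-plane and \eqref{eq:BL} becomes the classical one-sided pair.

\subsection{The Stokes constant}

For sequences of functions of $\xi>0$ we use the convolution
\[
(f*g)_n(\xi)=\sum_{j\in\Z}\int_0^\xi f_j(\xi')\,g_{n-j}(\xi-\xi')\,d\xi'.
\]

\begin{proposition}[Solution in the Borel plane]\label{prop:Borel}
The system
\begin{equation}\label{eq:conv}
P(n-\xi)\,\ups_n(\xi)=(\ups^{*5})_n(\xi),\qquad n\text{ odd},\quad 0<\xi\le\tfrac32,
\end{equation}
has a unique continuous $\ell^1$-valued solution $\ups=(\ups_n)_{n\,\mathrm{odd}}$ such that, as $\xi\to0$,
\begin{equation}\label{eq:germ}
\frac{\ups_1+\ups_{-1}}2=\sqrt{\frac{\kappa}{\pi\xi}}+O(\xi^{3/4}),\quad
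\ups_1-\ups_{-1}=O(\xi^{1/4}),\quad \sum_{|n|\ge3}|\ups_n|=O(\xi).
\end{equation}
All its components are non-negative. If $\ups_<$ denotes its restriction to $]0,1]$, extended by zero, then
\[
\Theta:=(\ups_<^{*6})_2(2)>0 .
\]
\end{proposition}

The half-width of the snakes will be
\begin{equation}\label{eq:W}
W=\frac{4\pi\Theta}{3\kappa\eps}\,e^{-2\pi/\eps}
=\frac{160\,\pi\,\Theta}{27\,s}\,\exp\Big(-\frac{8\pi\sqrt{30}}{9\,s}\Big).
\end{equation}

\subsection{Pinned fronts}

Equation \eqref{eq:SH} has the first integral
\[
\Cal H=u_xu_{xxx}-\tfrac12u_{xx}^2+u_x^2+\tfrac{1+\mu}2u^2-\tfrac s4u^4+\tfrac16u^6 .
\]
A \emph{roll} is a solution $u=R(kx)$ with $R$ non-constant, even and $2\pi$-periodic. Its \emph{energy} $\Cal E$ is the mean value of the Lagrangian density
\begin{equation}\label{eq:lagr}
\tfrac12(u+u_{xx})^2+\tfrac\mu2u^2-\tfrac s4u^4+\tfrac16u^6 .
\end{equation}
A \emph{Maxwell point} is a value of $\mu$ for which some roll has $\Cal H=\Cal E=0$.

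\begin{theorem}[Pinned fronts]\label{thm:fronts}
For every sufficiently small $s>0$ there are a Maxwell point $\mu_M=\eps^2+o(\eps^3)$, and $\pi$-periodic $C^2$ functions $\mu(\varphi)$ and $k(\varphi)=1+o(\eps)$, with the following properties. For $\mu=\mu(\varphi)$ equation \eqref{eq:SH} has a solution
\[
u_\varphi(x)=2A(kx)\cos(kx+\varphi)+O(\eps^{5/4}),\qquad k=k(\varphi),
\]
which converges exponentially to $0$ as $x\to-\infty$ and to a translate of a roll as $x\to+\infty$. Moreover,
\[
\mu(\varphi)=\mu_M+W\big(\cos2\varphi+o(1)\big),
\]
where $o(1)$ is in the $C^2$ norm. In particular, these fronts fill a $\mu$-interval of length $2W(1+o(1))$.
\end{theorem}

\subsection{Snakes and ladders}

Let $L_0$ be the smallest number in $\frac\pi4+\frac\pi2\Z$ exceeding $80\,\eps^{-2}$.

\begin{theorem}[Snakes and ladders]\label{thm:snakes}
For every sufficiently small $s>0$ there are $\pi$-periodic functions $L_j(\psi)=j\pi/2+o(1)$, with $o(1)$ in the $C^1$ norm, indexed by the integers $j>2L_0/\pi$, such that the following holds. Let
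\[
\Sigma=\big\{(L,\psi)\mid L\ge L_0,\ \psi\in\tfrac\pi2\Z\big\}\ \cup\ \bigcup_j\big\{(L_j(\psi),\psi)\mid\psi\in\R\big\}.
\]
There is a continuous family, parametrized by $\Sigma$, of exponentially localized solutions of \eqref{eq:SH}, with $k=1+o(\eps)$ and
\begin{align}
u(x)&=2\big[A(L+kx)+A(L-kx)-\sqrt{\kappa\eps}\,\big]\cos(kx+\psi)+O(\eps^{5/4}),\label{eq:shape}\\
\mu&=\mu_M+W\big(\cos2L\,\cos2\psi+o(1)\big).\label{eq:mu}
\end{align}

\noindent\textbf{(i)} The solutions are even for $\psi\in\pi\Z$ and odd for $\psi\in\frac\pi2+\pi\Z$. On these lines the $o(1)$ in \eqref{eq:mu} is in the $C^2$ norm with respect to $L\ge L_0$. Hence each line has one non-degenerate fold near each $L=j\pi/2$, and no other fold.

\smallskip
\noindent\textbf{(ii)} For $\psi\notin\frac\pi2\Z$ the solution is neither even nor odd about any point. Thus each arc $L=L_j(\psi)$, $0<\psi<\frac\pi2$, is a rung of asymmetric solutions joining the even branch to the odd one.
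\end{theorem}

The intermediate value theorem now gives:

\begin{corollary}
Let $0<\vartheta<1$ and let $s>0$ be small enough. If $|\mu-\mu_M|\le\vartheta W$, then \eqref{eq:SH} has even, odd and asymmetric localized solutions of arbitrarily large $L^2$ norm.
\end{corollary}

\subsection{Remark on the scope of the results}

We do not classify all localized solutions, follow the branches below $L_0$, or discuss temporal stability. The proof that $\Theta>0$ uses that the non-linearity at $s=0$ is a pure fifth power. It does not apply as it stands to the quadratic--cubic equation of \cite{CK}.

\section{Preliminaries on analytic functions in a strip}

Let $1\le\Lambda\le1/\eps$. In this section the constants are also independent of $\Lambda$. Put
\[
T=\{|\Im t|<\pi/\eps-\Lambda\},\qquad
\rho(t)=\min\{|t-i\pi/\eps|,\ |t+i\pi/\eps|,\ 1/\eps\},
\]
so that $\Lambda\le\rho\le1/\eps$ on $T$.

\begin{definition}
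For $p\ge0$, let $\Cal X_p$ be the Banach space of analytic functions $f$ on $T$ that have a limit $f^\infty$ as $\Re t\to+\infty$ and a finite norm
\[
\|f\|_p=\eps^{-p}|f^\infty|+\sup_{t\in T}\rho(t)^p\,e^{\eps|\Re t|/4}\,\big|f(t)-f^\infty 1_{\{\Re t>0\}}\big| .
\]
For $U(t,\theta)=\sum_nU_n(t)e^{in\theta}$ we set $\|U\|_p=\sum_ne^{|n|}\|U_n\|_p$. We write $f=O_p$ if $\|f\|_p\le C$. For $f\in\Cal X_p$, the symbols $\Re f$ and $\Im f$ mean the analytic continuations of these functions from the real axis.
\end{definition}

One has $|f|\le\|f\|_p\,\rho^{-p}$ and, for $p,p'\ge0$,
\begin{equation}\label{eq:alg}
\|fg\|_{p+p'}\le\|f\|_p\|g\|_{p'},\quad
\|\eps^{p'}f\|_{p+p'}\le\|f\|_p,\quad
\|f\|_p\le\Lambda^{-p'}\|f\|_{p+p'} .
\end{equation}
Formula \eqref{eq:A} gives $A^{(j)}=O_{j+1/2}$.

The next bound has the weight used in \cite{K}.

\begin{lemma}\label{lem:B}
If $f\in\Cal X_p$, then $\Cal B[f']$ is analytic for $|\Im\xi|\le\eps/5$, and there
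\[
|\Cal B[f'](\xi)|\le\frac C\eps\,\|f\|_p\,\frac{e^{2\Lambda|\Re\xi|}}{1+e^{-2\pi\Re\xi/\eps}} .
\]
\end{lemma}

\begin{proof}
By Cauchy's inequality, $|f'|\le C\|f\|_pe^{-\eps|\Re t|/4}$ for $|\Im t|\le\pi/\eps-2\Lambda$. Move the line of integration to the upper edge of this strip if $\Re\xi\ge0$, and to the lower edge otherwise.
\end{proof}

\begin{lemma}[Multipliers]\label{lem:mult}
Let $m(\xi)$ be analytic for $|\Im\xi|\le\eps$. Suppose that its derivatives of order $0,\dots,12$ have $L^1$ norm at most $C$ on each horizontal line of this strip. Then, for $0\le p\le6$, one has $(m(D)f)^\infty=m(0)f^\infty$ and
\begin{gather*}
\|m(D)f\|_p\le C\|f\|_p,\qquad \|m(D)f-m(0)f\|_p\le C\|f'\|_p,\\
\|m(D)f-m(0)f-m'(0)Df\|_p\le C\|f''\|_p .
\end{gather*}
\end{lemma}

\begin{proof}
The operator $m(D)$ is the convolution, along horizontal lines, with a kernel bounded by $C(1+|y|)^{-12}e^{-\eps|y|}$. For real $y$ we have $\rho(t)\le(1+|y|)\rho(t-y)$, so the translation by $y$ has norm at most $C(1+|y|)^pe^{\eps|y|/4}$ on $\Cal X_p$. Now insert Taylor's formula for $f(t-y)$, with integral remainder, into the convolution.
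\end{proof}

The real and imaginary parts of the linearized complex amplitude equation are given by the operators $K_\pm=-4\partial_t^2+V_\pm$, where
\[
V_+=\eps^2-9sA^2+50A^4,\qquad V_-=\eps^2-3sA^2+10A^4 .
\]
By \eqref{eq:A}, $K_+A'=0$ and $K_-A=0$.

\begin{lemma}\label{lem:K}
Let $g\in\Cal X_{p+2}$.

\noindent a) If $p>\frac32$ and $\int_\R gA'=0$, then $K_+f=g$ has a solution with $f(0)=0$.

\noindent b) If $p>\frac12$, $g^\infty=0$ and $\int_\R gA=0$, then $K_-f=g$ has a solution with $f^\infty=0$.

\noindent In both cases $f$ is linear in $g$, is real on $\R$ if $g$ is, and satisfies
\[
\|f\|_p+\|f'\|_{p+1}\le C\|g\|_{p+2}.
\]
\end{lemma}

\begin{proof}
Let $(h,j,t_0)$ be $(A',\frac32,0)$ in case a) and $(A,\frac12,+\infty)$ in case b). The function $h$ has no zero in $T$. Put
\begin{equation}\label{eq:green}
I(t)=\int_{-\infty}^thg=-\int_t^{+\infty}hg,\qquad f=-\frac h4\int_{t_0}^t\frac I{h^2}.
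\end{equation}
Then $K_\pm f=g$ and $f'=h'f/h-I/(4h)$. Rescaling $t$, we may assume that $\eps=1$, $0<\Lambda\le1$ and $\|g\|_{p+2}=1$.

We reach a point $t$ along the real axis and then along a vertical segment. On this segment $\rho(t')\ge C^{-1}(\rho(t)+|t-t'|)$, so the integral of $\rho^{-\ell}$ over it is at most $C\rho(t)^{1-\ell}$ whenever $\ell>1$. For $|\Re t|\le1$ we have $|h|\asymp\rho^{-j}$. Hence $|I|\le C\rho^{-p-1-j}$ and, since $p>j$, also $|f|\le C\rho^{-p}$.

For $\Re t\le-1$ we have $|h|\asymp e^{\Re t/2}$, so $I/h$ and $f$ are $O(e^{\Re t/4})$. For $\Re t\ge1$ in case b) we have $|h|\asymp1$, so $I/h$ and $f$ are $O(e^{-\Re t/4})$. For $\Re t\ge1$ in case a), $h$ is a constant multiple of $e^{-t}(1+O(e^{-\Re t}))$. Therefore $I/h=-g^\infty+O(e^{-\Re t/4})$ and $f=g^\infty/4+O(e^{-\Re t/4})$.

In all regions the bound on $f'$ follows from its formula. In the last one the two limits cancel.
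\end{proof}

\section{The regularized two-scale equation}

In the variable $t=kx$, equation \eqref{eq:SH} becomes
\[
F(u):=P(kD)u-N(u)=0,\qquad N(u)=-\mu u+su^3-u^5 .
\]
For a function $U(t,\theta)$ we write $U^\varphi(t)=U(t,t+\varphi)$, and we define $F(U)$ by replacing $D$ with $-i(\partial_t+\partial_\theta)$. Then $F(U^\varphi)=F(U)^\varphi$. The unknown $U$ will have only odd harmonics and will be real for real $t$, so it is enough to write equations for $n\ge1$.

Put $k=(1-\delta)^{-1}$ and $\mu=\eps^2+\nu$. On the first harmonic, the operator $P(kD)$ has the symbol $4(\xi+\delta)^2p_1(\xi)$, and on the $n$-th it has the symbol $p_n(\xi)$, where
\[
p_1(\xi)=\tfrac14k^2(1+k+k\xi)^2,\qquad p_n(\xi)=P(k(n+\xi)),\quad n\ge3 .
\]
For small $\delta$ the zeros of all the $p_n$ lie in $\xi<-\frac{15}8$. We remove them by adding an entire function that is negligible on $[-\frac32,\frac32]$.

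Fix an even $\chi_0\in C_c^\infty(]\!-\!\frac74,\frac74[)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-\frac{13}8,\frac{13}8]$. Let
\[
\chi(\xi)=C_\eps\int_\R\chi_0(\xi')\,e^{-\eps^{-3/2}(\xi-\xi')^2}d\xi',\qquad q=1-\chi,\qquad m_n=\frac1{p_n+q},
\]
where $C_\eps$ is chosen so that $q(0)=0$. For $|\Im\xi|\le\eps$ the modulus of the Gaussian exceeds its value at $\Re\xi$ by a factor of at most $e^{\sqrt\eps}$. Consequently, in this strip, $\chi(\xi)=\chi_0(\Re\xi)+o(1)$, each derivative of $\chi$ is uniformly bounded in $L^1\cap L^\infty$ on horizontal lines, and
\begin{equation}\label{eq:q}
|q(\xi)|\le Ce^{-\eps^{-3/2}/100}\qquad\text{for }|\Re\xi|\le\tfrac32 .
\end{equation}
Considering separately $|\Re\xi|\le\frac74$ and $|\Re\xi|\ge\frac74$, we get $|p_n+q|\ge C^{-1}(1+p_n(\Re\xi))$ in the strip, for small $\eps$ and $\delta$. Each derivative of $p_n$ in $(\xi,\delta)$ is $O(1+p_n(\Re\xi))$. Hence Lemma~\ref{lem:mult} applies to $\chi$, to the $m_n$ and to their $\delta$-derivatives, uniformly in $n$.

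The \emph{regularized system}, with an auxiliary parameter $c\in\C\cong\R^2$, is
\begin{equation}\label{eq:reg}
4(D+\delta)^2U_1=m_1(D)\big(N(U)_1+cA'\big),\qquad U_n=m_n(D)N(U)_n,\quad n\ge3 .
\end{equation}

\begin{proposition}[Solution on the strip]\label{prop:strip}
There is $\Lambda\ge1$ such that, for small $\eps$ and $|c|\le\eps^{5/2}$, system \eqref{eq:reg} has a solution $(U,\delta,\nu)$ of the form
\[
U=(A+a+ib)e^{i\theta}+(A+a-ib)e^{-i\theta}+w,\qquad w=\sum_{|n|\ge3}U_ne^{in\theta}.
\]
Here $a,b$ are real on $\R$, $b^\infty=0$, the numbers $\delta,\nu,U_n^\infty$ are real, and
\begin{equation}\label{eq:ball}
\|a\|_{7/4}+\|a'\|_{11/4}+\|b\|_{5/4}+\|b'\|_{9/4}+\|w\|_2+\frac{|\delta|}{\eps^{7/4}}+\frac{|\nu|}{\eps^{13/4}}\le1 .
\end{equation}
In this norm the solution is a smooth function of $\eps^{-5/2}c$, and each of its derivatives is bounded uniformly in $\eps$.
\end{proposition}

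\begin{proof}
We work in the ball \eqref{eq:ball} of the real Banach space of tuples $(a,b,w,\delta,\nu)$ with the stated properties. Expanding $N$ around $2A\cos\theta$ gives
\[
N(U)_1=-M+Q,\qquad M=4A''+V_+a+iV_-b+\nu A .
\]
The remainder $Q$ consists of $-\nu(a+ib)$, of terms linear in $w$ with a factor $sA^2$ or $A^4$, and of terms at least quadratic in $(a,b,w)$. By \eqref{eq:alg} their weights are at least $\frac{13}4+\frac54$, $\,2+2$ and $\frac32+2\cdot\frac54$, respectively. So $Q=O_4$.

The first equation of \eqref{eq:reg} is equivalent to
\begin{gather*}
K_+a+\nu A+i(K_-b-8\delta A')=G,\\
G:=(1-m_1(D))M+m_1(D)(Q+cA')+8i\delta(a'+ib')-4\delta^2U_1 .
\end{gather*}
The last three terms of $G$ are $O_4$. For the first term, note that $m_1(0)=1+O(\delta)$, $M=O_{5/2}$, $(M-4A'')'=O_{17/4}$ and $A^{(4)}=O_{9/2}$. Lemma~\ref{lem:mult} then gives
\[
G=4i\,m_1'(0)A'''+O_4 .
\]
Since $m_1'(0)$ is real, $\Re G=O_4$ and $\Im G=O_{7/2}$. Also $N(U)=O_{5/2}$. By \eqref{eq:alg},
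\begin{equation}\label{eq:gain}
\|\Re G\|_{15/4}+\|\Im G\|_{13/4}+\|N(U)\|_2\le C\Lambda^{-1/4}.
\end{equation}
The limits $G^\infty$ and $N(U)_n^\infty$ are real.

Define a new tuple by $\tilde w_n=m_n(D)N(U)_n$ for $n\geq3$, and
\begin{align*}
\tilde\nu&=\frac{\int_\R A'\Re G}{\int_\R AA'},& K_+\tilde a&=\Re G-\tilde\nu A,\\
\tilde\delta&=-\frac{\int_\R A\Im G}{8\int_\R AA'},& K_-\tilde b&=\Im G+8\tilde\delta A',
\end{align*}
solving the two equations by Lemma~\ref{lem:K}. As $\int_\R AA'=\kappa\eps/2$, we have
\[
|\tilde\nu|\le C\eps^{13/4}\|\Re G\|_{15/4},\qquad |\tilde\delta|\le C\eps^{7/4}\|\Im G\|_{13/4}.
\]
By \eqref{eq:gain}, the new tuple has norm at most $C\Lambda^{-1/4}$.

All terms above are polynomial in the unknowns and in $\eps^{-5/2}c$, apart from the smooth dependence of the $m_n$ on $\delta$. The same count of weights therefore bounds each derivative of this map by $C\Lambda^{-1/4}$. For $\Lambda$ large the map is a contraction, and its fixed point has the required properties.
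\end{proof}

From now on $\Lambda$ is fixed, and $U$, $k$, $\mu$, and hence $F$, are functions of $c$. On the real axis, \eqref{eq:ball} and Cauchy's inequality on discs of radius $1/\eps$ give
\begin{equation}\label{eq:real}
\begin{gathered}
U=2A\cos\theta+O(\eps^{5/4}),\qquad \partial_\theta U=-2A\sin\theta+O(\eps^{5/4}),\\
\partial_tU=2A'\cos\theta+O(\eps^{9/4}e^{-\eps|t|/4}).
\end{gathered}
\end{equation}
Since $q(0)=0$, the limit $R(\theta)=U^\infty(\theta)$ defines an exact roll. We denote its energy and first integral by $\Cal E(c)$ and $\Cal H(c)$.

Let $Y_n$ be the right-hand sides in \eqref{eq:reg}, extended to $n<0$ by conjugation, so that $Y=O_{5/2}$. From $p_nm_n=1-qm_n$ we get
\begin{equation}\label{eq:res}
F(U)=Bc+r,\qquad Bc:=A'(t)\,(ce^{i\theta}+\bar ce^{-i\theta}),\qquad r_n=-q(D)Y_n .
\end{equation}
In particular $F(U)=O_{5/2}$ and $F(U)^\infty=0$. Put
\[
\eta=e^{-3\pi/(2\eps)} .
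\]

\begin{lemma}\label{lem:r}
For real $t$ and $\theta$, the function $r$ and each of its derivatives in $(t,\theta,c)$ are bounded by $\eps^{-C}\eta\,e^{-\eps|t|/5}$.
\end{lemma}

\begin{proof}
We have $\Cal B[r_n]=q(\xi)\Cal B[Y_n']/(i\xi)$. Take the Laplace integral \eqref{eq:BL} along $\Im\xi=-\frac\eps5\operatorname{sign}t$. By Lemma~\ref{lem:B},
\[
|r_n^{(j)}(t)|\le\frac C\eps\,\|Y_n\|_{5/2}\,e^{-\eps|t|/5}\int|\xi|^{j-1}|q(\xi)|\,e^{-(\pi/\eps-2\Lambda)|\Re\xi|}\,|d\xi| .
\]
The part $|\Re\xi|\ge\frac32$ of the integral is $O(\eta)$. So is the rest, by \eqref{eq:q}. The weights $e^{|n|}$ control the $\theta$-derivatives, and the same argument applies to the $c$-derivatives of $Y$.
\end{proof}

Thus the residual may be much larger than $W$, but its square is much smaller.

\section{Confluence and solution in the Borel plane}

Let $c=0$ and $t=i\pi/\eps+z$. By \eqref{eq:ball} and Montel's theorem, every sequence $\eps\to0$ has a subsequence along which $U$ and $Y$ converge, locally uniformly on the half-plane $\Im z<-\Lambda$, to functions $U^0$ and $Y^0$. Thanks to the weights $e^{|n|}$, the sequences of harmonics converge in $\ell^1$. Following $\arg A$ along the imaginary axis, we find
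\[
A\to\omega\sqrt\kappa\,(iz)^{-1/2}=\omega\int_0^\infty\sqrt{\frac\kappa{\pi\xi}}\;e^{-i\xi z}d\xi,\qquad\omega=e^{i\pi/4}.
\]
The limits of $a,b,w$ are bounded by $|z|^{-7/4}$, $|z|^{-5/4}$, $|z|^{-2}$.

Recall that an analytic function on the half-plane which is $O(|z|^{-p})$, $p>1$, is the one-sided Laplace transform of a continuous function bounded by $C\xi^{p-1}e^{2\Lambda\xi}$. The bound follows by taking the Borel integral along $\Im z=-\max\{2\Lambda,1/\xi\}$. Hence, for $\Im z<-2\Lambda$,
\[
U_n^0(z)=\omega\int_0^\infty\ups_n(\xi)\,e^{-i\xi z}d\xi,
\]
where $\ups$ is continuous on $]0,\infty[$ with values in $\ell^1$ and satisfies \eqref{eq:germ}.

The limit $F^0$ of $F(U)$ has the harmonics $P(n+D)U_n^0+((U^0)^5)_n$. Since $\omega^4=-1$, their Borel transforms are $\omega\Phi_n$, where
\[
\Phi_n=P(n-\xi)\ups_n-(\ups^{*5})_n .
\]
On the other hand, the kernel of $\chi(D)$ converges in $L^1$ to that of $\chi_0(D)$, so \eqref{eq:res} gives $F^0=(\chi_0(D)-1)Y^0$. Therefore $\Phi=0$ on $]0,\frac32]$, which is \eqref{eq:conv}.

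\begin{proof}[Proof of Proposition~\ref{prop:Borel}]
Existence has just been shown.

\emph{Uniqueness.} Let $f$ be the difference of two solutions, and write $f_{\pm1}=\alpha\pm\beta$. Let $M_0$ be the supremum over $]0,\xi_0]$ of the largest of
\[
\xi^{-3/4}|\alpha|,\qquad \xi^{-1/4}|\beta|,\qquad \xi^{-1}\textstyle\sum_{|n|\ge3}|f_n| .
\]
It is finite by \eqref{eq:germ}. The fourth convolution power of $\sqrt{\kappa/(\pi\xi)}$ is $\frac3{10}\xi$, and $P(\pm1-\xi)=4\xi^2+O(\xi^3)$. Subtracting the two systems, we get, as $\xi\to0$,
\begin{gather*}
4\xi^2\alpha=15\,\xi*\alpha+O(M_0\xi^3),\qquad 4\xi^2\beta=3\,\xi*\beta+O(M_0\xi^3),\\
\textstyle\sum_{|n|\ge3}|f_n|=O(M_0\xi^{9/4}).
\end{gather*}
As $\xi*\xi^\ell=\xi^{\ell+2}/((\ell+1)(\ell+2))$, this gives
\[
M_0\le\big(\max\{\tfrac{60}{77},\tfrac4{15}\}+C\xi_0^{1/4}\big)M_0.
\]
So $f=0$ on $]0,\xi_0]$ for small $\xi_0$.

Now use the norm $|f|_\lambda=\sum_n\int_0^{3/2}|f_n|e^{-\lambda\xi}d\xi$. It is submultiplicative for the convolution, and the norms of both solutions tend to $0$ as $\lambda\to\infty$. The symbol $P(n-\xi)$ has a positive lower bound outside the set
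\[
\Gamma=\{(n,\xi)\mid n=\pm1,\ \xi\le\xi_0\},
\]
and $f$ vanishes on $\Gamma$. Thus \eqref{eq:conv} gives $|f|_\lambda\le\frac12|f|_\lambda$ for large $\lambda$, and $f=0$.

\emph{Positivity.} The complex conjugate of $\ups$ is also a solution, so $\ups$ is real. By \eqref{eq:germ} it is positive on $\Gamma$ if $\xi_0$ is small. Split it into positive and negative parts, $\ups=\ups^+-\ups^-$. Since $P\ge0$ and $(\ups^+)^{*5}\ge0$,
\[
P(n-\xi)\,\ups_n^-\le\big|\big(\ups^{*5}-(\ups^+)^{*5}\big)_n\big| .
\]
As $\ups^-$ vanishes on $\Gamma$, we obtain $|\ups^-|_\lambda\le C|\ups|_\lambda^4|\ups^-|_\lambda$, so $\ups^-=0$.

Next, $P(\pm1-\xi)\ups_{\pm1}\ge10\,\ups_{\pm1}^{*3}*\ups_{\mp1}^{*2}$. The strict positivity of $\ups_{\pm1}$ therefore spreads from $\xi<\xi_0$ to $\xi<5\xi_0$, and by iteration to the whole interval. Finally, $\Theta\ge15\,\big((\ups_<)_1^{*4}*(\ups_<)_{-1}^{*2}\big)(2)>0$.
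\end{proof}

The force acting on a front will be expressed by the integrals
\[
J_j(c)=\int_\R\big(F(U)\,\partial_tU\big)_j(t)\,e^{ijt}\,dt,\qquad j\in2\Z .
\]

\begin{proposition}\label{prop:J}
One has $J_0(c)=\Cal E(c)$. Each $c$-derivative of $J_j$, including $J_j$ itself, is bounded by $\eps^{-C}e^{-|j|(\pi/\eps-2\Lambda)}$, uniformly in $j$. Moreover,
\[
J_2(0)=-\tfrac{2\pi}3\big(\Theta+o(1)\big)e^{-2\pi/\eps}.
\]
\end{proposition}

\begin{proof}
Since $\partial_tU$ decays at both ends, we may integrate by parts in $J_0$. The integrand becomes the $t$-derivative of the $\theta$-mean of the density \eqref{eq:lagr}, with $\partial_x=k(\partial_t+\partial_\theta)$. This gives $J_0=\Cal E$. The bounds on $J_j$ follow by moving the path to $\Im t=\pm(\pi/\eps-2\Lambda)$.

On the upper of these lines $\partial_tU$ is bounded and $|F(U)|\le C\rho^{-5/2}e^{-\eps|\Re z|/4}\le C|z|^{-5/2}$. Along a subsequence as above, dominated convergence gives
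\[
e^{2\pi/\eps}J_2(0)\to\int_{\Im z=-2\Lambda}(F^0\partial_zU^0)_2\,e^{2iz}dz=2\pi\,(\Phi*\xi\ups)_2(2),
\]
where we used $-i\omega^2=1$. As $\Phi$ vanishes on $]0,1]$, we may replace $\xi\ups$ by $\xi\ups_<$. Put $\ups_>=\ups-\ups_<$. On $]1,2[$ a convolution can contain at most one factor $\ups_>$, so there
\[
\Phi=P(n-\xi)\ups_>-5\,\ups_>*\ups_<^{*4}-\ups_<^{*5}.
\]
The symbol $P(n-\xi)$ is invariant under $(n,\xi)\mapsto(2-n,2-\xi)$, so it can be moved to the other factor of the convolution. Using \eqref{eq:conv} on $]0,1]$, and the fact that multiplication by $\xi$ is a derivation of the convolution product, we get
\[
\big(P\ups_>*\xi\ups_<\big)_2(2)=\big(\ups_>*\xi(\ups_<^{*5})\big)_2(2)=5\big(\ups_>*\ups_<^{*4}*\xi\ups_<\big)_2(2).
\]
Hence the terms with $\ups_>$ cancel, and
\[
(\Phi*\xi\ups)_2(2)=-\big(\ups_<^{*5}*\xi\ups_<\big)_2(2)=-\tfrac26\,(\ups_<^{*6})_2(2)=-\tfrac13\Theta .
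\]
By Proposition~\ref{prop:Borel} this limit does not depend on the subsequence.
\end{proof}

\section{Solutions to the equation \eqref{eq:SH}}

In this section $t$ is real, $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\R)$, and $H^j_*$, $L^2_*$ are the Sobolev spaces with the weight $\cosh(\eps t/8)$. A quantity depending on $\varphi$, or on $(L,\psi)$, is called $\tO(\eta^j)$ if it is bounded by $\eps^{-C}\eta^j$ together with its derivatives of order at most two in these parameters.

Let $\Cal L_\varphi=P(kD)-N'(U^\varphi)$, taken at $c=0$.

\begin{lemma}[Right inverse]\label{lem:S}
There are real linear operators $S_\varphi:L^2_*\to H^4_*\times\C$, $g\mapsto(v,d)$, such that
\[
\Cal L_\varphi v+(Bd)^\varphi=g .
\]
They are smooth in $\varphi$ and satisfy $S_\varphi=\tO(1)$ and $S_{\varphi+\pi}g=(v,-d)$.
\end{lemma}

\begin{proof}
Let $\theta=t+\varphi$. We look for $v$ in the form
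\[
v=2\Re\big[(2-kD)(e^{i\theta}Z)\big]=2\Re\big[e^{i\theta}\big(Z-k(D+\delta)Z\big)\big].
\]
The even part of $\frac14(2-\xi)(\xi+1)^2$ is $\frac12$. So if $4(kD-1)^2(e^{i\theta}Z)=h$ with $h$ real, then $P(kD)v=h$. It is therefore enough to solve
\begin{equation}\label{eq:Z}
4k^2(D+\delta)^2Z-e^{-i\theta}N'(U^\varphi)v+e^{-i\theta}(Bd)^\varphi=e^{-i\theta}g .
\end{equation}

Pass to the variable $\tau=\eps t$ and divide by $\eps^2$. Put $\hat d=\sqrt{\kappa/\eps}\,d$, $\hat A=(1+e^{-\tau})^{-1/2}$ and $\hat K_\pm=\eps^{-2}K_\pm$; the last operators do not depend on $\eps$. We regard the left-hand side of \eqref{eq:Z} as an operator
\[
\{Z\in H^1_*\mid\Re Z(0)=0\}\times\C\longrightarrow H^{-1}_*,
\]
with norms taken in the variable $\tau$. By \eqref{eq:ball} and \eqref{eq:real}, its norm changes by $o(1)$ if we replace $\delta$ and $\nu$ by $0$, $U$ by $2A\cos\theta$, and $v$ by $2\Re(e^{i\theta}Z)$. The coefficients are then trigonometric polynomials in $\theta=\tau/\eps+\varphi$, whose own coefficients are bounded in $C^1$. For $j\ne0$, multiplication by $e^{ij\tau/\eps}$ has norm $O(\eps)$ from $H^1_*$ to $H^{-1}_*$, by an integration by parts. So the operator differs by $o(1)$ in norm from its mean over $\theta$, which is
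\[
(Z,\hat d)\mapsto\hat K_+\Re Z+i\hat K_-\Im Z+\hat d\hat A' .
\]

This last operator is injective. Indeed, pairing with $\hat A'$ and $i\hat A$ gives $\hat d=0$. Decay at $-\infty$ then makes $\Re Z$ a multiple of $\hat A'$ and $\Im Z$ a multiple of $\hat A$. Both multiples vanish, by the condition at $0$ and by decay at $+\infty$.

It is also surjective. For data in $L^2_*$, choose $\hat d$ so that the two orthogonality conditions of Lemma~\ref{lem:K} hold, and use \eqref{eq:green}. After conjugation by the weight, the maps $g\mapsto I/h$ and $I/h\mapsto f$ of \eqref{eq:green} have kernels $O(e^{-|\tau-\tau'|/8})$, so they are bounded on $L^2_*$. Data in $H^{-1}_*$ are reduced to this case by first inverting $4-4\partial_\tau^2$. Adding a multiple of $\hat A'$ restores $\Re Z(0)=0$.

Hence \eqref{eq:Z} is uniquely solvable for small $\eps$, smoothly in $\varphi$, with bounds polynomial in $1/\eps$. Both $v$ and $P(kD)v$ lie in $L^2_*$, so $v\in H^4_*$. Replacing $\varphi$ by $\varphi+\pi$ changes $(Z,d)$ to $(-Z,-d)$.
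\end{proof}

Put $W_0=\kappa\eps W=\frac{4\pi}3\Theta e^{-2\pi/\eps}$. Since $\Theta>0$, we have $\eps^{-C}\eta^2=o(W_0)$.

\begin{lemma}[Balance of forces]\label{lem:force}
There are numbers $\mu_*$ and $\gamma=\kappa\eps(1+o(1))$, depending only on $\eps$, with the following property. Let the parameter be $\varphi$, or let it be $(L,\psi)$ with $\varphi=\pm\psi-L$. If $c=\tO(\eta)$ and $v=\tO(\eta)$ in $H^4_*$, then
\begin{gather}
\big\langle F(U^\varphi+v),(\partial_tU)^\varphi\big\rangle=\Cal E(c)-W_0\big(\cos2\varphi+o(1)\big),\label{eq:force}\\
\Cal E(c)=\gamma\big(\mu(c)-\mu_*\big)+\tO(\eta^2),\label{eq:E}
\end{gather}
where $o(1)$ is in the $C^2$ norm.
\end{lemma}

\begin{proof}
The linearization of $F$ at $U^\varphi$ is symmetric. It sends $(\partial_tU)^\varphi$ to $(\partial_tF(U))^\varphi$, which is $\tO(\eta)$ by \eqref{eq:res} and Lemma~\ref{lem:r}. Hence the term of \eqref{eq:force} linear in $v$ is $\tO(\eta^2)$, and so are the higher terms. The term without $v$ equals $\sum_jJ_j(c)e^{ij\varphi}$, with $J_{-j}=\bar J_j$. Proposition~\ref{prop:J} gives \eqref{eq:force}.

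The function $R$ is a critical point of the mean of \eqref{eq:lagr} among $2\pi$-periodic functions. So only the explicit dependence on $\mu$ and $k$ contributes to the differential of $\Cal E$. For the roll $u=R(kx)$, both $k\,\partial_k\Cal E$ and $\Cal E-\Cal H$ equal the mean of $2u_{xx}^2-2u_x^2$. Thus
\[
d\Cal E=\tfrac12\operatorname{mean}(R^2)\,d\mu+(\Cal E-\Cal H)\,\frac{dk}k .
\]
At $c=0$, both $\Cal E=J_0$ and $\Cal H=\langle F(U^\varphi),(U^\varphi)'\rangle$ are $O(\eps^{-C}\eta)$, by Lemma~\ref{lem:r}. Let $\gamma=\frac12\operatorname{mean}(R^2)$ at $c=0$; by \eqref{eq:real}, $\gamma=\kappa\eps(1+o(1))$. The function $\Cal E(c)-\gamma\mu(c)$ has differential $O(\eps^{-C}\eta)$ at $0$, and its higher derivatives are $O(\eps^{-C})$. This gives \eqref{eq:E} with $\mu_*=\mu(0)-\Cal E(0)/\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fronts}}

Let $\Cal N_\varphi(v,c)=F(U^\varphi+v)-F(U^\varphi)-\Cal L_\varphi v$, where $F$ and $U$ are taken at $c$. This is a smooth map from a neighborhood of $0$ in $H^4_*\times\C$ to $L^2_*$. It vanishes to second order at $(v,c)=0$, and its derivatives are $O(\eps^{-C})$. By Lemmas~\ref{lem:r} and \ref{lem:S}, the right-hand side of
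\begin{equation}\label{eq:fix}
(v,c)=-S_\varphi\big[r^\varphi(c)+\Cal N_\varphi(v,c)\big]
\end{equation}
is a contraction of a ball of radius $\eps^{-C}\eta$. Differentiating \eqref{eq:fix} shows that the fixed point is $\tO(\eta)$. The shift $\varphi\mapsto\varphi+\pi$ changes it to $(-v,c)$.

By \eqref{eq:res}, $F(U^\varphi+v)=0$. This is the required front; its shape and the estimates of $k$ and $\mu-\eps^2$ follow from \eqref{eq:real} and \eqref{eq:ball}.

The front tends to $0$ at $-\infty$, so its roll has $\Cal H=0$. By \eqref{eq:force},
\[
\Cal E(c(\varphi))=W_0\big(\cos2\varphi+o(1)\big).
\]
This vanishes for some $\varphi$, and the corresponding value $\mu_M$ of $\mu$ is a Maxwell point. By \eqref{eq:E}, $\mu_M=\mu_*+O(\eps^{-C}\eta^2)$. Hence \eqref{eq:E} holds with $\mu_M$ in place of $\mu_*$, and the formula for $\mu(\varphi)$ follows.
\qed

\subsection{Proof of Theorem~\ref{thm:snakes}}

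\paragraph{Gluing.}
Let $L\ge L_0$ and $\psi\in\R$, and put $\varphi_1=\psi-L$, $\varphi_2=-\psi-L$. The unknowns are $(v_j,c_j)\in H^4_*\times\C$, $j=1,2$. Set
\[
c=\tfrac12(c_1+c_2),\qquad d=\tfrac12(c_2-c_1),
\]
and take $U,R,F,N$ at this common value $c$. Define
\begin{gather*}
f_j=U^{\varphi_j}+v_j,\qquad g_j=f_j-R^{\varphi_j},\qquad \check g_j(t)=g_{3-j}(2L-t),\\
u_{L,\psi}(y)=f_1(L+y)+f_2(L-y)-R(y+\psi).
\end{gather*}
Since $R$ is even and solves the equation,
\[
F(u_{L,\psi})(y)=F(f_1)(L+y)+F(f_2)(L-y)+I_1(L+y),
\]
where
\[
I_j=N(R^{\varphi_j}+g_j)+N(R^{\varphi_j}+\check g_j)-N(R^{\varphi_j})-N(R^{\varphi_j}+g_j+\check g_j)
\]
and $I_1(L+y)=I_2(L-y)$. Fix a smooth function $\zeta$ with $\zeta(y)+\zeta(-y)=1$ and $\zeta(y)=0$ for $y\ge1$. We solve
\begin{equation}\label{eq:fix2}
(v_j,c_j)=-S_{\varphi_j}\big[r^{\varphi_j}(c)+\Cal N_{\varphi_j}(v_j,c)+\zeta(\cdot-L)I_j\big],\qquad j=1,2 .
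\end{equation}

The function $I_j$ is $g_j\check g_j$ times a polynomial in bounded functions, and $|g_j(t)|\le C\min\{1,e^{-\eps t/8}\}$. For $t\le L+1$ this gives
\[
\cosh(\eps t/8)\,|I_j(t)|\le Ce^{-\eps L/8}\cdot e^{\eps(2L-t)/8}\,|g_{3-j}(2L-t)| .
\]
The product after the dot has $L^2$ norm $O(\eps^{-C})$ on $t\le L+1$, and $e^{-\eps L/8}\le\eta^2$ by the choice of $L_0$. So the last term in \eqref{eq:fix2} is $O(\eps^{-C}\eta^2)$ in $L^2_*$. The same estimate holds for its derivatives of order at most two in the unknowns and in $(L,\psi)$, because translation is a $C^2$ map $\R\times H^4\to H^1$.

Hence \eqref{eq:fix2} is solved by contraction like \eqref{eq:fix}, uniformly in $L$, and its solution is $\tO(\eta)$. It satisfies
\begin{gather}
F(f_j)+\zeta(\cdot-L)I_j=(-1)^{j+1}(Bd)^{\varphi_j},\label{eq:half}\\
F(u_{L,\psi})(y)=(Bd)^{\varphi_1}(L+y)-(Bd)^{\varphi_2}(L-y).\label{eq:whole}
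\end{gather}
The function $u_{L,\psi}(kx)$ decays exponentially, has the form \eqref{eq:shape}, and solves \eqref{eq:SH} whenever $d=0$. Uniqueness of the fixed point gives
\begin{equation}\label{eq:sym}
u_{L,-\psi}(y)=u_{L,\psi}(-y),\qquad u_{L,\psi+\pi}=-u_{L,\psi}.
\end{equation}
It also shows that $c$ is even in $\psi$, $d$ is odd in $\psi$, and both are $\pi$-periodic.

\paragraph{Reduction to one equation.}
The expression $F(u)u'$ is the derivative of $\Cal H$, so $\langle F(u_{L,\psi}),u_{L,\psi}'\rangle=0$. Insert \eqref{eq:whole} and \eqref{eq:real}. The oscillating terms and the tail of the opposite front contribute $o(\eps|d|)$. Each of the two terms of \eqref{eq:whole} therefore gives $2\Im d\int AA'+o(\eps|d|)$, and it follows that
\[
\Im d=o(|d|).
\]
In the same way, since $\int A'^2=\kappa\eps^2/8$,
\[
\lambda_j:=\big\langle(Bd)^{\varphi_j},(\partial_tU)^{\varphi_j}\big\rangle=\tfrac14\kappa\eps^2\Re d+o(\eps^2|d|).
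\]
Consequently, $d=0$ if and only if $\Delta:=-(\lambda_1+\lambda_2)/(2W_0)$ vanishes.

Pair \eqref{eq:half} with $(\partial_tU)^{\varphi_j}$. By \eqref{eq:force},
\begin{equation}\label{eq:two}
(-1)^{j+1}\lambda_j=\Cal E(c)-W_0\big(\cos2\varphi_j+o(1)\big),\qquad j=1,2 .
\end{equation}
Subtracting the two identities gives $\Delta=\sin2\psi\,\sin2L+o(1)$ in the $C^2$ norm. The function $\Delta$ is odd and $\pi$-periodic in $\psi$, so it vanishes for $\psi\in\frac\pi2\Z$. Hence
\[
\Delta=\sin2\psi\,\big(\sin2L+o(1)\big),
\]
now with $o(1)$ in the $C^1$ norm. By the implicit function theorem, the zero set of $\Delta$ is a set $\Sigma$ as in the statement.

On $\Sigma$ we have $\lambda_1=\lambda_2=0$. The average of the two identities \eqref{eq:two}, together with \eqref{eq:E}, gives \eqref{eq:mu}. On the lines $\psi\in\frac\pi2\Z$ the $\lambda_j$ vanish identically, so there the error is small in the $C^2$ norm with respect to $L$. The parity on these lines follows from \eqref{eq:sym}. This proves (i).

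\paragraph{Asymmetry.}
Suppose that $u_{L,\psi}(\tau-y)=\pm u_{L,\psi}(y)$ for some $\tau$ and all $y$. By \eqref{eq:sym},
\[
u_{L,\psi'}(\cdot-\tau)=u_{L,\psi}\qquad\text{for some }\psi'\in-\psi+\pi\Z .
\]
Comparing the envelopes in \eqref{eq:shape} at $y=\pm L$ gives $\eps\tau=o(1)$. Comparing the phases then gives $\sigma:=\psi'-\psi-\tau=o(1)$, after changing $\psi'$ by a multiple of $2\pi$.

For $|y+L|\le\pi$, consider the function $(\tau',\sigma')\mapsto u_{L,\psi+\tau'+\sigma'}(y-\tau')$ on the segment from $(0,0)$ to $(\tau,\sigma)$. It equals $U(L+y-\tau',y+\psi+\sigma')$, taken at $c=0$, up to an error $O(\eps^{-C}\eta)$ in $C^1$. Its values at the two ends agree. By \eqref{eq:real},
\[
\tau A'(0)\cos(y+\psi)+\sigma A(0)\sin(y+\psi)=o\big(\eps^{3/2}|\tau|+\eps^{1/2}|\sigma|\big).
\]
Evaluating at a zero of the sine and at a zero of the cosine yields $\tau=\sigma=0$. Then $\psi'=\psi$, so $\psi\in\frac\pi2\Z$. This proves (ii).
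\qed

\end{document}
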